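\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{defin}{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Qb}{\overline{\mathbb{Q}}_p}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\af}{\mathbf{A}_f}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\begin{document}
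\title[Galois representations for Shimura varieties of Hodge type]{\textbf{GALOIS REPRESENTATIONS AND LOCAL TO GLOBAL COMPATIBILITY FOR SHIMURA VARIETIES OF HODGE TYPE} $(l\neq p)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To every system of Hecke eigenvalues in the $p$-adic or mod $p$ cohomology of a Shimura variety of Hodge type we attach the Galois representation of the reflex field predicted by Langlands and Kottwitz. No local hypothesis is imposed and no endoscopic classification is used. The representations vary in a family over a big Hecke algebra. If $p$ does not divide the number of components of the centre, their constituents at every place away from $p$ are among those given by the Fargues-Scholze correspondence.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In \cite{Pau} Paulin compared two objects attached to a point of the eigencurve: a smooth representation of $GL_2(\Q_l)$, and the restriction at $l$ of a global Galois representation. For a general Shimura variety there are now $p$-adic families of eigenforms, and Fargues and Scholze \cite{FS} attach a parameter to each local component. What has been missing is the global Galois representation, even at classical points. The cohomology does not simply supply it. An endoscopic form is expected to contribute only part of its Galois representation, and that part occurs with unknown multiplicity. In this paper we construct the whole representation for every Shimura variety of Hodge type.

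More precisely, let $(G,X)$ be a Shimura datum of dimension $d$, with reflex field $E$, centre $Z$ and Hodge cocharacter $\mu$. Let $r=r_{-\mu}$ be the associated representation of the $L$-group of $G_E$, and $n$ its dimension. Fix any prime $p$ and a sufficiently small tame level $K^p=\prod K_l$. Let $S$ consist of $p$ and the primes where $K_l$ is not hyperspecial. An \emph{eigensystem} is a character $x$ of the centre of the Hecke algebra of level $K^p$, with values in $k=\Qb$ or $\Fb$. At a place $v$ of $E$ outside $S$ it gives a Hecke polynomial $x(H_v)$ of degree $n$. For every $v\mid l\neq p$ it gives a Fargues-Scholze parameter $\varphi_{x,l}$ (see \S5.3), and we put
$$\sigma_{x,v}=(r\circ\varphi_{x,l}|_{W_{E_v}})\otimes|\cdot|^{-d/2}.$$
Write $\Phi_v$ for a geometric Frobenius element.

\begin{thmA}
Let $(G,X)$ be of Hodge type, $P\subset G(\Qp)$ a compact open subgroup, and $V$ a continuous finite dimensional representation of $P$ over a finite extension of $\Qp$ or $\F_p$. Let $x$ be an eigensystem occurring in $H^i(\Sh_{K^pP},V)$ or $H^i_c(\Sh_{K^pP},V)$ for some $i$. Then there is a continuous semisimple representation
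$$\rho_x:G_E\rightarrow GL_n(k),$$
unramified outside $S$, with the following properties.
\begin{enumerate}
\item The characteristic polynomial of $\rho_x(\Phi_v)$ is $x(H_v)$ for all $v$ outside a finite set depending only on $K^p$. This also holds for every $v$ above a prime $l\notin S$ at which $G$ splits.
\item If $p\nmid\#\pi_0(Z)$, then for every $v\nmid p$ each irreducible constituent of $\rho_x|_{W_{E_v}}$ is a constituent of $\sigma_{x,v}$. In particular the two have the same semisimplification if the first is multiplicity free or the second is irreducible.
\end{enumerate}
\end{thmA}

This covers all cohomological cuspidal automorphic representations of $G$, and all torsion classes. For $GSp_{2g}$ it gives the $2^g$-dimensional spin representation, and for the PEL data of type $D$ it gives half-spin representations. The $\rho_x$ are specialisations of one determinant over the big Hecke algebra of a definite inner form of $G$ (Theorem \ref{det}). That determinant is constructed for data of abelian type as well.

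Theorem A falls short of the full conjecture in three respects. It does not give a homomorphism into the $L$-group. It says nothing at $p$. At the bad places it determines neither multiplicities in general nor monodromy, so for $GL_2$ part (2) is weaker than Paulin's theorem.

The closest earlier work is that of Kret and Shin \cite{KS1,KS2}. They construct representations into the dual group for $GSp_{2g}$ and forms of $GSO_{2m}$, assuming a Steinberg local component. For symplectic, orthogonal and unitary groups, representations attached to the standard representation of the dual group come from transfer to $GL_N$ (see \cite{Shin}), but this does not reach the spin representations. Scholze \cite{Sch} showed that torsion eigensystems are limits of holomorphic cusp forms, which gives Galois representations whenever those forms are known to have them. Daniels, van Hoften, Kim and Zhang \cite{D1,D2} proved the analogue of (2) for representations that occur in cohomology.

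The proof runs as follows. Let $I$ be a definite inner form of $G$ which agrees with $G$ away from $p$ and $\infty$. In \S2 we compare the point count of Kisin, Shin and Zhu \cite{KSZ} with the trace formula for $I$, using an Euler-Poincar\'e function at $p$ to remove the endoscopic terms. This is Kottwitz's device \cite{K88}, used as in \cite{KS1}. For eigensystems which are special at $p$ it gives a multiple of the desired character. In \S3 we show that these eigensystems are dense in the big Hecke algebra of $I$. In \S4 we show that every eigensystem of the Shimura variety is a point of that algebra. In \S5 we remove the multiplicity by an elementary lemma, which replaces the Hodge-Tate argument of \cite[VII.1.8]{HT}, and then interpolate.

We claim no novelty for the ideas behind \S\S3--4. Density of points of a given type at $p$ is studied by Emerton and Pa\v sk\=unas \cite{EP}, and Fintzen and Shin \cite{FiS} use congruences to remove a supercuspidality hypothesis. Section 4 follows Serre's evaluation of modular forms at supersingular points \cite{Ser}, in the $p$-adic form due to Howe \cite{Howe}.

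\section{The Classical Case}

Except in \S4, $(G,X)$ is any datum of abelian type for which $Z$ has equal $\Q$-rank and $\R$-rank. Data of Hodge type have this property. We fix an inner form $I$ of $G$ such that $I(\R)$ is compact modulo its centre and the inner twist is trivial over $\af^p$, and we identify $I(\af^p)$ with $G(\af^p)$. We take $K^p$ so small that $K^pP$ is neat for every compact open $P$ in $G(\Qp)$ or $I(\Qp)$.

Fix $\Qb\cong\mathbb{C}$. Let $L\subset\Qb$ be a finite extension of $\Qp$ which splits $G$ and $I$ and contains a square root of every prime. We enlarge it when necessary. Its ring of integers, uniformiser and residue field are $\cO$, $\varpi$ and $\F$. We use the following notation:

\medskip\noindent
$\cH_l$: the centre of $\cO[K_l\backslash G(\Q_l)/K_l]$, and $\cH=\bigotimes'_{l\neq p}\cH_l$.

\smallskip\noindent
$M[x]$: the generalised $x$-eigenspace of an $\cH$-module $M$.

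\smallskip\noindent
$Y=I(\Q)\backslash I(\af)/K^p$, and $\cC=C(Y,L)$ the space of continuous functions.

\smallskip\noindent
$\xi$: an irreducible algebraic representation of $G_L\cong I_L$, called \emph{regular} if its highest weight is regular.

\smallskip\noindent
$H^i_c(\xi)=\varinjlim_PH^i_c(\Sh_{K^pP,\overline E},\mathcal{L}_\xi)\otimes_L\Qb$, and $\cA(\xi)=(\cC\otimes\xi)^{\rm sm}\otimes_L\Qb$.

\medskip
Here ``sm'' denotes the smooth vectors for $I(\Qp)$. The space $\cA(\xi)$ is the sum of the $\pi_f^{K^p}$ over the automorphic representations of $I$ with $\pi_\infty=\xi^\vee$, with multiplicities. Hence $\cH$ acts semisimply on it. The Galois action on $H^i_c(\xi)$ is unramified outside $S$ \cite{LS}.

\begin{defin}
Let $v\mid l\notin S$. The Hecke polynomial $H_v\in\cH_l[X]$ is the polynomial whose value at an unramified parameter $\varphi$ is $\det(X-q_v^{d/2}r(\varphi(\Phi_v)))$. We write $h_{v,m}\in\cH_l$ for the sum of the $m$-th powers of its roots.
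\end{defin}

Our sign conventions are those of \cite{KSZ}. Thus $h_{v,m}$ is the base change of the spherical function used there to count points over $\F_{q_v^m}$.

Let $H$ be $G$ or $I$. Let $H^1\subset H(\Qp)$ be the common kernel of the $|\chi|$, for $\chi$ a $\Qp$-rational character. For a facet $F$ of the reduced building let $P_F$ be its stabiliser in $H^1$, a compact open subgroup, and let $\epsilon_F$ be the orientation character of $P_F$. Put
$$e_F=\vol(P_F)^{-1}\epsilon_F1_{P_F},\qquad f_H=\sum_{F\bmod H^1}(-1)^{\dim F}e_F.$$
Let $A$ be the maximal $\Qp$-split central torus. Up to a positive constant and conjugation of its terms, $f_H$ is the Euler-Poincar\'e function of $H/A$ cut off to $H^1$. We use three standard facts (\cite[\S2]{K88}, \cite[Appendix A]{KS1}, \cite[Ch.~XI]{BW}).
\begin{itemize}
\item[(E1)] $f_H(1)\neq0$.
\item[(E2)] Let $\gamma$ be strongly regular with centraliser $T$. The orbital integral of $f_H$ at $\gamma$ vanishes unless $\gamma$ is elliptic and lies in $H^1$. In that case it is a fixed positive multiple of $\vol(T(\Qp)/A(\Qp))^{-1}$.
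\item[(E3)] $\tr\pi(f_H)=\sum(-1)^i\dim H^i(H^1,\pi)$. If $\pi$ is irreducible and unitary, and no noncompact simple factor of $H_{\rm sc}(\Qp)$ acts trivially on it, then only the degree $q(H)=\rank_{\Qp}H_{\rm sc}$ contributes.
\end{itemize}

\begin{prop}\label{trace}
For each $\xi$ there is a constant $C\neq0$ with the following property. If $v\mid l\notin S$ and $h\in\bigotimes'_{l'\neq p,l}\cH_{l'}\otimes\Qb$, then for all large $m$
$$\sum_i(-1)^i\tr\big(\Phi_v^m\,h\,f_G\mid H^i_c(\xi)\big)=C\tr\big(h\,h_{v,m}\,f_I\mid\cA(\xi)\big).$$
\end{prop}

\begin{proof}
By \cite[Theorem 1]{KSZ} the left side is a sum, over the elliptic endoscopic data of $G$, of elliptic parts of stable trace formulae. The test functions have transfers of $f_G$ as their components at $p$. The trace on the right is the trace of $h\,h_{v,m}f_If_\infty$ on automorphic forms for $I$, where $f_\infty$ is a nonzero multiple of $\tr\xi$. As $I$ is anisotropic modulo its centre, its trace formula has only elliptic terms. It is therefore a sum of the same kind \cite{K86,Lab}, involving transfers of $f_I$.

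Let $T\subset H_{\Qp}$ be an elliptic maximal torus. The conjugacy classes in the stable class of a strongly regular element of $T(\Qp)$ are indexed by $\ker(H^1(\Qp,T)\rightarrow H^1(\Qp,H))$. This group is dual to $\widehat T^{G_{\Qp}}/Z(\widehat G)^{G_{\Qp}}$. By (E2) the orbital integral of $f_H$ is the same at all these classes. A non-principal endoscopic datum has a non-central element $s$, which gives a nontrivial character $\kappa$ of the group. So the $\kappa$-orbital integrals vanish, and we may take the transfer of $f_H$ to be zero.

Only the term for the quasi-split inner form $G^*$ remains on each side, and we compare the two test functions. Away from $p$, $l$ and $\infty$ both are transfers of $h$. At $l$ both are $h_{v,m}$, by the base change fundamental lemma. At $p$, elliptic tori transfer to all inner forms, and the number of classes computed above is the same for $G$ and $I$. So by (E2) the stable orbital integrals agree up to a nonzero constant. At $\infty$ the regular stable orbital integrals of both functions vanish off the elliptic set. On that set each is a nonzero constant times $\tr\xi(\gamma)$, for a fixed measure on the elliptic torus (see \cite[\S7]{K90} for the left side). None of these constants depends on $h$, $v$ or $m$. The distribution on $G^*$ is stable, so the result follows.
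\end{proof}

For an eigensystem $x$ over $\Qb$ define a virtual representation of $G_E$ by
$$W_{\xi,x}=(-1)^{d+q(G)}\sum_{i,F}(-1)^{i+\dim F}\big[e_FH^i_c(\xi)[x]\big].$$

\begin{lem}\label{pos}
If $\xi$ is regular then $W_{\xi,x}$ is the class of a true representation.
\end{lem}

\begin{proof}
We first replace $H_c$ by the intersection cohomology $IH$ of the minimal compactification. Their Euler characteristics differ by the compactly supported cohomology of the boundary strata, with coefficients in the intersection complex. In the limit over all levels, the strata attached to a proper rational parabolic $Q$ contribute modules induced from admissible $Q(\af)\times G_E$-modules \cite{Pink}. These are parabolically induced at $p$. By (E2) and the formula for an induced character, $f_G$ has trace zero on them.

By Zucker's conjecture \cite{Loo,SS} and \cite{BC}, $IH$ is computed by the discrete spectrum. Since $\xi$ is regular it lies in degree $d$ \cite{VZ}. So $IH^d=\bigoplus\pi_f\otimes\tau(\pi_f)$, where the $\tau(\pi_f)$ are Galois representations and the $\pi$ are discrete automorphic representations with the infinitesimal character of $\xi^\vee$. Each $\pi_p$ is unitary up to a twist which is trivial on $G^1$.

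Suppose that a noncompact factor of $G_{\rm sc}(\Qp)$ acts trivially on $\pi_p$. By strong approximation the real points of a $\Q$-simple factor of $G_{\rm sc}$ then act trivially on $\pi_\infty$, contradicting regularity. Hence $(-1)^{q(G)}\tr\pi_p(f_G)\geq0$ by (E3).
\end{proof}

\begin{defin}
Put $e_\xi(x)=\tr(f_I\mid\cA(\xi)[x])$, and let $\cX_\xi$ be the finite set of $x$ with $e_\xi(x)\neq0$. We call $x$ \emph{special at $p$} if it lies in $\cX_\xi$ for some regular $\xi$.
\end{defin}

\begin{prop}\label{class}
Let $\xi$ be regular. For $x\in\cX_\xi$ the number $c(x)=\dim W_{\xi,x}/n$ is positive. For every $v\mid l\notin S$ and $m\geq0$,
\begin{equation}\label{sum}
\sum_y\tr(\Phi_v^m\mid W_{\xi,y})=\sum_yc(y)\,y(h_{v,m}),
\end{equation}
where $y$ runs over the elements of $\cX_\xi$ which agree with $x$ away from $l$.
\end{prop}

\begin{proof}
Only finitely many eigensystems $y$ occur in the spaces $e_FH^i_c(\xi)$ and $e_F\cA(\xi)$. For almost all $l$ they are distinguished by Hecke operators away from $l$. Taking $h$ to be a projector in Proposition \ref{trace} gives
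$$\tr(\Phi_v^m\mid W_{\xi,y})=(-1)^{d+q(G)}C\,e_\xi(y)\,y(h_{v,m})$$
for almost all $v$ and all large $m$. Both sides are linear combinations of sequences $z^m$ with $z\neq0$, so they agree for all $m\geq0$. If $y\notin\cX_\xi$ we get $W_{\xi,y}=0$. If $y\in\cX_\xi$, the case $m=0$ gives $c(y)=(-1)^{d+q(G)}Ce_\xi(y)\neq0$, and $c(y)>0$ by Lemma \ref{pos}. For arbitrary $l\notin S$, take $h$ to be the projector onto the eigensystems which agree with $x$ away from $l$. This gives (\ref{sum}).
\end{proof}

\section{The $p$-adic Case}

\subsection{The Big Hecke Algebra}
A compact open $P\subset I(\Qp)$ acts freely on $Y$ with finitely many orbits. So the dual $\cC'$ is a finite free module over the noetherian ring $L[[P]]=\cO[[P]][1/p]$. Define
$$\T=\varprojlim_{P,m}\ \mathrm{im}\big(\cH\rightarrow\End C(Y/P,\cO/\varpi^m)\big).$$
This is a profinite ring which acts faithfully on $\cC$ and commutes with $I(\Qp)$.

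The eigensystem $x$ of a nonzero eigenfunction $\phi\in C(Y,\Cp)$ extends continuously to $\T$. Indeed, scale $\phi$ to have norm one and choose $P$ fixing $\phi$ modulo $\varpi^m$. If $h$ kills $C(Y/P,\cO/\varpi^m)$ then $|x(h)|\leq|\varpi|^m$. In particular this applies to the eigensystems in $\cA(\xi)$.

\begin{lem}\label{sep}
There is a finite set $\Sigma\supset S$ such that two eigensystems occurring in $\cC\otimes_L\Qb$ are equal if they agree on $\cH_l$ for all $l\in\Sigma\setminus\{p\}$.
\end{lem}

\begin{proof}
The dual $M$ of $C(Y\times Y,L)$ is a noetherian $L[[P\times P]]$-module. So the sum of the submodules $(h\otimes1-1\otimes h)M$, over all $l$ and all $h\in\cH_l$, is attained using a finite set $\Sigma$ of primes. A function on $Y\times Y$ killed by these operators for $l\in\Sigma$ is then killed by all of them. Apply this to the product of the two eigenfunctions.
\end{proof}

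\subsection{Ranks}
Let $P_0\subset I(\Qp)$ be an open uniform pro-$p$ subgroup and $P_i=P_0^{p^i}$. The rings $L[[P_0]]$ and $\F[[P_0]]$ are noetherian domains. For a finitely generated module $M$ over either ring, Harris's theorem (see \cite[Theorem 2.1]{BLLS}) says that the coinvariants satisfy
\begin{equation}\label{harris}
\dim M_{P_i}/[P_0:P_i]\longrightarrow\rank M.
\end{equation}
For a closed $I(\Qp)$-stable subspace $\Pi\subset\cC$ put $\rk\Pi=\vol(P_0)\rank_{L[[P_0]]}\Pi'$. This is independent of $P_0$.

Fix a Weyl-invariant Euclidean norm on the weights of $I$. Let $U_a$ be the space of regular functions on $I_L$ spanned by the matrix coefficients of those $\xi$ whose highest weight has norm at most $a$. Under right translation $U_a\cong\bigoplus\xi^{\oplus\dim\xi}$. It is self-dual, and $U_aU_b\subset U_{a+b}$. By Weyl's dimension formula, $\dim U_a$ is asymptotic to a positive multiple of $a^{\dim I}$, and the non-regular $\xi$ contribute $o(\dim U_a)$.

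\begin{lem}\label{rank}
For $\Pi$ as above and each facet $F$ of the building of $I$,
$$\lim_{a\rightarrow\infty}\frac{\dim e_F(\Pi\otimes U_a)^{\rm sm}}{\dim U_a}=\frac{\rk\Pi}{\vol(P_F)}.$$
\end{lem}

\begin{proof}
Write $P=P_F$ and take $P_0$ normal in $P$. The numerator is the dimension of $\Hom_{L[[P]]}(\Pi'\otimes\epsilon_F,U_a)$. So it suffices to prove that every finitely generated $L[[P]]$-module $M$ satisfies
$$\dim\Hom(M,U_a)/\dim U_a\longrightarrow\rho(M):=\rank_{L[[P_0]]}M/[P:P_0].$$

We first bound the upper limit. Choose a finitely generated $\cO[[P]]$-lattice in $M$, with reduction $\overline M$. Reducing a finite free $\cO[[P_0]]$-resolution of the lattice shows that $\overline M$ and $M$ have the same rank. Restriction embeds $U_a$ in $C(P,L)$. Let $\overline U_a\subset C(P,\F)$ be the reduction of its unit ball.

Fix $i$. Polynomials are dense in $C(P,L)$, so $C(P/P_i,\F)\subset\overline U_b$ for some $b$. Put $N=C(P/P_i,\F)\cdot\overline U_a$. Then $\overline U_a\subset N\subset\overline U_{a+b}$. Moreover $N$ is induced from the $P_i$-module $N_0=1_{P_i}N$. As $P_i$ is pro-$p$, $N_0$ is a successive extension of trivial modules. Hence
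$$\dim\Hom(M,U_a)\leq\dim\Hom_P(\overline M,N)\leq\dim\overline M_{P_i}\cdot\dim N_0\leq\frac{\dim\overline M_{P_i}}{[P:P_i]}\dim U_{a+b}.$$
Let $a\rightarrow\infty$ and then $i\rightarrow\infty$. By (\ref{harris}) the upper limit is at most $\rho(M)$.

Now choose an exact sequence $0\rightarrow M_1\rightarrow L[[P]]^s\rightarrow M\rightarrow0$. It gives
$$s\dim U_a\leq\dim\Hom(M,U_a)+\dim\Hom(M_1,U_a).$$
The upper bound for $M_1$ shows that the lower limit for $M$ is at least $s-\rho(M_1)=\rho(M)$.
\end{proof}

\subsection{Density}

\begin{prop}\label{dense}
If $t\in\T$ vanishes at every eigensystem which is special at $p$, then $t=0$.
\end{prop}

\begin{proof}
Let $\Pi$ be the kernel of $t$ on $\cC$. By semisimplicity, $(\Pi\otimes\xi)^{\rm sm}\otimes\Qb$ is the sum of the $\cA(\xi)[x]$ with $x(t)=0$. So for regular $\xi$ the function $f_I$ has the same trace on $(\Pi\otimes\xi)^{\rm sm}$ as on $(\cC\otimes\xi)^{\rm sm}$. For any $\xi$ both traces are $O(\dim\xi)$, because $\cC'$ is free over each $L[[P_F]]$.

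Sum over the constituents of $U_a$, divide by $\dim U_a$ and apply Lemma \ref{rank}. We obtain $f_I(1)\rk\Pi=f_I(1)\rk\cC$. By (E1), $\Pi'=\cC'/t\cC'$ has the same rank as $\cC'$. Thus $t\cC'$ is a submodule of rank zero in a free module over a domain, and it vanishes.
\end{proof}

\begin{lem}\label{nzd}
If $l\notin S$, a nonzero $\delta\in\cH_l$ is not a zero divisor in $\T$.
\end{lem}

\begin{proof}
Suppose $\delta t=0$ with $t\neq0$. Then $\delta$ kills $t\cC'$, which has positive rank, so $\cC'/\delta\cC'$ has positive rank. By (\ref{harris}) the kernel of $\delta$ on $C(Y/P_i,\mathbb{C})$ has dimension at least a fixed positive multiple of $\#(Y/P_i)$, for large $i$.

Let $h\in\cH_l\otimes\mathbb{C}$. The diagonal entries of $h$ on $C(Y/P_i,\mathbb{C})$ come from $\gamma\in I(\Q)$ with $g^{-1}\gamma g\in\mathrm{supp}(h)K^pP_i$, where $g$ lies in a fixed compact set. There are finitely many such $\gamma$, and for large $i$ only $\gamma=1$ remains. So the trace of $h$ is eventually $h(1)\#(Y/P_i)$. The normalised spectral measures of these unitary Hecke modules therefore converge weakly to the spherical Plancherel measure. That measure is absolutely continuous on a compact torus \cite{Mac}, so it gives measure zero to the closed set $\delta=0$. This contradicts the first paragraph.
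\end{proof}

\section{$p$-adic Families of Eigensystems on the Shimura Variety}

In this section $(G,X)$ is of Hodge type, embedded in a Siegel datum $(G',X')$, and we make a particular choice of $I$. We assume that $K^p$ lies in a principal congruence subgroup of $G'$ of level at least $3$. Write $\Sh$ and $\Sh'$ for the limits over all levels. Then $\Sh(\Cp)$ is a closed subspace of $\Sh'(\Cp)$.

By weak approximation there is a maximal $\Q$-torus $T\subset G$ which is elliptic at $p$ and through which some $h_0\in X$ factors. The special point $y_0=[h_0,1]$ gives a CM abelian variety, with reduction $A_0$ over $\Fb$. Let $I$ be the $\Q$-group of self-quasi-isogenies of $A_0$ which fix the Hodge tensors, as in \cite{KMS}.

\begin{lem}
The group $I$ satisfies the conditions of \S2.
\end{lem}

\begin{proof}
The Newton cocharacter of $y_0$ is a $\Qp$-rational fractional cocharacter of $T$, so it is central in $G$. By the Shimura-Taniyama formula a power of the Frobenius of $A_0$ is central. Tate's theorem with Hodge tensors \cite[Theorem 6]{KMS} identifies $I_{\Q_l}$ with the centraliser of a sufficiently divisible power of Frobenius. Thus the level structure gives $I_{\Q_l}\cong G_{\Q_l}$ for $l\neq p$, and $I(\af^p)\cong G(\af^p)$.

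Complex multiplication embeds $T$ in $I$, and these isomorphisms are the identity on $T$. So $I$ and $G$ have the same root datum with respect to $T$, and there is a $\overline\Q$-isomorphism between them which is the identity on $T$. Any two such isomorphisms differ by an inner automorphism. Hence this is an inner twist, trivial over $\af^p$. Positivity of the Rosati involution shows that $I(\R)$ is compact modulo its centre.
\end{proof}

Let $\omega$ be the Hodge line bundle. At infinite level it is equivariantly the pullback of a line bundle along the Hodge-Tate period map $\pi_{HT}$. The group $G'(\af^p)$ acts trivially on the flag variety and on that bundle \cite[Theorem 4.1.1]{Sch}.

\begin{lem}\label{hol}
The eigensystem of a nonzero eigenform $f\in H^0(\Sh_{K^pP,\Cp},\omega^j)$ extends continuously to $\T$.
\end{lem}

\begin{proof}
Let $\mathcal{M}$ be the set of $\Cp$-points of the infinite level Rapoport-Zink space of the polarised group $A_0[p^\infty]$. The group $I(\Qp)$ acts continuously on $\mathcal{M}$ by changing the framing. The uniformisation map for the Siegel tower (\cite[Ch.~6]{RZ}, \cite[\S6]{SW}),
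$$\Theta:\mathcal{M}\times G'(\af^p)\rightarrow\Sh'(\Cp),$$
is continuous, $G'(\af)$-equivariant and invariant under $I(\Q)$. The composite $\pi_{HT}\circ\Theta$ does not depend on the framing, so it is invariant under $I(\Qp)$.

Consider the points $y\in\Sh(\Cp)$ with the same reduction as $y_0$ in the tower of integral models of \cite{KMS}. Their image in $\Sh_{K^pP}(\Cp)$ is nonempty and open. As $G(\af)$ acts transitively on the connected components of $\Sh$, we have $f(yg)\neq0$ for some such $y$ and some $g=g_pg^p\in G(\af)$. Write $yg_p=\Theta(z,1)$.

The closure $D$ of $I(\Q)$ in $I(\Qp)$ is an open subgroup \cite[Theorem 7.9]{PR}. Define
$$\theta:D\times I(\af^p)\rightarrow\Sh'(\Cp),\qquad\theta(u_p,u^p)=\Theta(u_pz,u^p).$$
For $\gamma\in I(\Q)$ we have $\theta(\gamma,u^p)=yg_p\gamma^{-1}u^p\in\Sh(\Cp)$, with $\gamma$ viewed in $G(\af^p)$. By continuity $\theta$ takes all its values in $\Sh(\Cp)$. These values lie in one fibre of $\pi_{HT}$, on which $\omega$ has a $G(\af^p)$-invariant trivialisation. So $f\circ\theta$, extended by zero, is a continuous function $Y\rightarrow\Cp$ with the same eigensystem as $f$. It is nonzero at $(1,g^p)$, and we conclude by \S3.1.
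\end{proof}

\begin{prop}\label{transfer}
Every eigensystem $x$ as in Theorem A extends continuously to $\T$.
\end{prop}

\begin{proof}
Give $\cH$ the topology induced by $\T$. It acts semisimply on each space of holomorphic cusp forms of weight $\omega^j$ and level $K^pP$, so by Lemma \ref{hol} it acts continuously on them. Scholze's theorem \cite[Theorem 4.3.1]{Sch} says that for any topology with this property, every element of
$$\widetilde H^i_c(\cO/\varpi^m)=\varinjlim_PH^i_c(\Sh_{K^pP},\cO/\varpi^m)$$
has an open annihilator. (It is stated there with the similitude factor removed, which makes no difference to the proof.)

Suppose $V$ is defined over $L$, with a $P$-stable lattice $V^0$, and that $x$ occurs in $H^i_c(\Sh_{K^pP},V)$. The Hochschild-Serre spectral sequence filters $H^i_c(\Sh_{K^pP},V^0/\varpi^m)$ in $i+1$ steps. The graded pieces are finite subquotients of the groups $H^a(P,\widetilde H^{i-a}_c(\cO/\varpi^m)\otimes V^0)$. So one open ideal $J$ kills them all, and $J^{i+1}$ kills $H^i_c(\Sh_{K^pP},V^0)/\varpi^m$. Therefore $|x(h)|\leq|\varpi|^{m/(i+1)}$ for $h\in J$. As $m$ is arbitrary, $x$ is continuous. If $V$ is defined over $\F$, the same argument gives $x(J)=0$.

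Poincar\'e duality reduces the case of $H^i$ to that of $H_c^{2d-i}$, at the cost of composing $x$ with the involution $h(g)\mapsto h(g^{-1})$. This involution is continuous, since it is the adjoint for the standard pairing on $C(Y/P,\cO/\varpi^m)$.
\end{proof}

\section{Galois Side}

We return to the generality of \S2.

\subsection{Removing the Multiplicity}
Call nonzero numbers $z_1,\dots,z_n$ \emph{separated} if, for each $i$, the value $z_i^n$ is taken by no other monomial of degree $n$ in $z_1,\dots,z_n$. Separated numbers are distinct.

\begin{lem}\label{root}
Let $W$ be a $\Qb$-vector space of dimension $cn$, and let $\Gamma\subset GL(W)$ be a group acting semisimply. Suppose that the characteristic polynomial of every element of $\Gamma$ is a $c$-th power. Suppose that for some $g\in\Gamma$ it is $\prod(X-z_i)^c$ with the $z_i$ separated. Then $W\cong W_0^{\oplus c}$ for some representation $W_0$.
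\end{lem}

\begin{proof}
For $u\in\End W$ let $P_u$ be the monic polynomial of degree $n$ whose roots have power sums $\tr(u^j)/c$ for $1\leq j\leq n$. Then $Q(u)=P_u(u)$ is a homogeneous polynomial map of degree $n$ from $\End W$ to itself. If $Q(u)=0$, the sequence $\tr(u^j)/c$ satisfies the recurrence defined by $P_u$. It therefore equals the sequence of power sums for all $j$, and $u$ has characteristic polynomial $P_u^c$.

Every $u$ in the Zariski closure of $\Gamma$ has characteristic polynomial $P_u^c$, so $Q(u)=0$ if $u$ is also semisimple. The closure is reductive, and in characteristic zero the semisimple elements are dense in each of its components. Hence $Q$ vanishes on $\Gamma$. In particular $g=\sum z_ie_i$, where the $e_i$ are orthogonal idempotents of rank $c$ in the semisimple algebra $B$ spanned by $\Gamma$. Fix $i$ and put $e=e_i$.

Suppose that $Q(ug^ju')=0$ for all $j\geq0$. As a function of $j$ this is a combination of the $j$-th powers of the monomials of degree $n$ in the $z$'s. By separatedness the coefficient of $(z_i^n)^j$ is $Q(ueu')$, which must therefore vanish. By induction on the number of occurrences of $e$, the map $Q$ vanishes on every word in $e$ and elements of $\Gamma$.

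Let $w$ be such a word which begins and ends with $e$. It has rank at most $c$ and characteristic polynomial $P_w^c$. So either $w$ is nilpotent, or $P_w=X^{n-1}(X-z)$ with $z\neq0$. In the second case $w$ is invertible on $eW$, and $Q(w)=0$ gives $w=ze$. In the first case $w$ has rank less than $c$. The same is then true of $w\gamma e$ for every $\gamma\in\Gamma$, so this word is nilpotent and $\tr(w\gamma)=\tr(w\gamma e)=0$. The trace form on $B$ is nondegenerate, so $w=0$.

Thus $eBe=\Qb e$. This means that $e$ has rank one on one simple $B$-module and kills the others. That module occurs in $W$ with multiplicity $\rank e=c$. Since $\sum e_i=1$, every simple $B$-module arises in this way.
\end{proof}

\subsection{Galois Representations in Families}
We use determinants in the sense of Chenevier \cite{Che}.

\begin{thm}\label{det}
There is a continuous $n$-dimensional determinant $\mathcal{D}$ of $G_E$ with values in $\T$, unramified outside $S$, such that $\mathcal{D}(X-\Phi_v)=H_v$ for all $v$ outside $\Sigma$. The same equality holds for every $v$ above a prime $l\notin S$ at which $G$ splits.
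\end{thm}

\begin{proof}
Choose a prime $l_0\notin\Sigma$ at which $G$ splits, and $v_0\mid l_0$. The roots of $H_{v_0}$ are the functions $z_\nu=l_0^{d/2}\nu$ on the dual torus, where $\nu$ runs over the weights of $r$. These weights are distinct and form one Weyl orbit, so they have equal length. Hence $n\nu$ is a sum of $n$ weights in only one way. Let $\delta$ be the product of all the differences between a $z_\nu^n$ and another monomial of degree $n$ in the roots. It is nonzero, and it is symmetric in the roots, so it lies in $\cH_{l_0}$.

Let $\cX$ be the set of $x$ which are special at $p$ and have $x(\delta)\neq0$. If $t\in\T$ vanishes on $\cX$, then $\delta t=0$ by Proposition \ref{dense}, and $t=0$ by Lemma \ref{nzd}. As $\T$ is compact, the map
\begin{equation}\label{emb}
\T\longrightarrow\prod_{x\in\cX}x(\T)
\end{equation}
is a closed embedding.

Let $x\in\cX$, say $x\in\cX_\xi$ with $\xi$ regular. Let $W$ be the semisimple representation with class $W_{\xi,x}$. For $v$ outside $\Sigma$, Lemma \ref{sep} shows that the sums in (\ref{sum}) have the single term $y=x$. So the eigenvalues of $\Phi_v$ on $W$ are the roots of $x(H_v)$, with their multiplicities multiplied by $c(x)$. At $v_0$ the roots are separated, so $c(x)$ is an integer. By the Chebotarev density theorem every element of $G_E$ has a characteristic polynomial on $W$ which is a $c(x)$-th power. Lemma \ref{root} gives $W\cong\rho_x^{\oplus c(x)}$, and $\rho_x(\Phi_v)$ has characteristic polynomial $x(H_v)$ for all $v$ outside $\Sigma$.

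The $\rho_x$ define a continuous determinant with values in the product in (\ref{emb}). Its characteristic polynomials lie in $\T[X]$ on a dense subset of $G_E$. So it descends to $\T$ by \cite[Example 2.32]{Che}. This is $\mathcal{D}$.

Finally let $v\mid l\notin S$ with $G$ split at $l$. The discriminant $\Delta$ of $H_v$ is then nonzero. Let $x\in\cX$ with $x(\Delta)\neq0$. For each $y$ in (\ref{sum}), Chebotarev shows that $W_{\xi,y}$ has character $c(y)\tr\rho_x$. All the $c(y)$ are positive, so no root cancels on the right of (\ref{sum}). Hence each of the $n$ distinct roots of $x(H_v)$ is an eigenvalue of $\rho_x(\Phi_v)$. Thus $\Delta\cdot(\mathcal{D}(X-\Phi_v)-H_v)$ vanishes on $\cX$, and so it is zero. Lemma \ref{nzd} removes the factor $\Delta$.
\end{proof}

By \cite[Theorem A]{Che}, every continuous $x:\T\rightarrow k$ now has a continuous semisimple representation $\rho_x$ with determinant $x\circ\mathcal{D}$. Any eigenvariety constructed from $\cC$ also inherits a pseudocharacter from $\mathcal{D}$, as the eigencurve does in \cite[\S5.1]{Pau}.

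\subsection{Local-Global Compatibility}
Assume that $p\nmid\#\pi_0(Z)$, and let $v\mid l\neq p$. The functions on the stack of $L$-parameters for $G_{\Q_l}$ over $\cO$ map to the integral Bernstein centre \cite[\S IX.5]{FS}, and hence to $\cH_l$. So an eigensystem $x$ determines a semisimple parameter $\varphi_{x,l}$. If $x$ comes from an automorphic representation $\pi$, this is the Fargues-Scholze parameter of $\pi_l$.

The representation $r\otimes|\cdot|^{-d/2}$ gives a vector bundle of rank $n$ on the stack, with an action of $W_{E_v}$. For $\alpha\in\cO[W_{E_v}]$ let $R_\alpha$ be the characteristic polynomial of $\alpha$ on this bundle. Then $x(R_\alpha)$ is the characteristic polynomial of $\sigma_{x,v}(\alpha)$. The next lemma is the argument of \cite{D1,D2}, in the form we need.

\begin{lem}\label{CH}
The operator $R_\alpha(\alpha)$ is nilpotent on $H^i_c(\xi)$.
\end{lem}

\begin{proof}
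Take coefficients $\cO/\varpi^m$, infinite level at $l$, and any sufficiently small level away from $l$. By \cite{D2} the compactly supported cohomology of the Shimura variety has the form $i_1^*T_r(\mathcal{F})[-d](-d/2)$, equivariantly for $G(\Q_l)\times W_{E_v}$. Here $\mathcal{F}$ is a complex on $\mathrm{Bun}_G$, $T_r$ is the Hecke operator, and $i_1$ is the inclusion of the trivial stratum. The twisted Hecke operator is the spectral action of our vector bundle \cite[Theorem X.0.1]{FS}. So $R_\alpha(\alpha)$ kills the cohomology groups, by the Cayley-Hamilton theorem.

To prove the lemma we may shrink $K^p$, so assume that $K_l$ is pro-$l$. Then $R_\alpha(\alpha)$ kills $H^j_c(\Sh_{K^pP},\cO/\varpi^m)$ for all $j$, $P$ and $m$. A lattice $\xi^0$ in $\xi$ becomes constant modulo $\varpi^m$ after shrinking $P$. By Hochschild-Serre, $R_\alpha(\alpha)^{i+1}$ kills $H^i_c(\Sh_{K^pP},\xi^0/\varpi^m)$. Now pass to the limit over $m$.
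\end{proof}

\begin{thm}\label{lgc}
For every continuous $x:\T\rightarrow k$, each irreducible constituent of $\rho_x|_{W_{E_v}}$ is a constituent of $\sigma_{x,v}$.
\end{thm}

\begin{proof}
First let $x\in\cX$. By construction every constituent of $\rho_x$ occurs in some $H^i_c(\xi)[x]$. By Lemma \ref{CH} the eigenvalues of $\rho_x(\alpha)$ are roots of $x(R_\alpha)$. So the remainder of $R_\alpha^n$ on division by the monic polynomial $\mathcal{D}(X-\alpha)$ vanishes on $\cX$. By (\ref{emb}) it is zero in $\T[X]$. Hence, for every continuous $x$, each eigenvalue of $\rho_x(\alpha)$ is an eigenvalue of $\sigma_{x,v}(\alpha)$.

Suppose that a constituent $\tau$ of $\rho_x|_{W_{E_v}}$ does not occur in $\sigma_{x,v}$. By the Jacobson density theorem some $\alpha\in k[W_{E_v}]$ is invertible on $\tau$ and nilpotent on $\sigma_{x,v}$. After enlarging $L$ and rescaling, $\alpha$ comes from $\cO[W_{E_v}]$. This is a contradiction.
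\end{proof}

\begin{thm}[Theorem A]
Let $(G,X)$ be of Hodge type. Every eigensystem $x$ occurring in $H^i(\Sh_{K^pP},V)$ or $H^i_c(\Sh_{K^pP},V)$ has a continuous semisimple representation $\rho_x:G_E\rightarrow GL_n(k)$, unramified outside $S$, with properties (1) and (2) of the introduction.
\end{thm}

\begin{proof}
Take $I$ as in \S4. By Proposition \ref{transfer}, $x$ extends continuously to $\T$. Theorem \ref{det} gives $\rho_x$ and (1), and Theorem \ref{lgc} gives the first assertion of (2). The second assertion follows because both representations have dimension $n$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BLLS} N. Bergeron, P. Linnell, W. L\"uck, R. Sauer, \emph{On the growth of Betti numbers in $p$-adic analytic towers}, Groups Geom. Dyn. 8 (2014).
\bibitem{BC} A. Borel, W. Casselman, \emph{$L^2$-cohomology of locally symmetric manifolds of finite volume}, Duke Math. J. 50 (1983).
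\bibitem{BW} A. Borel, N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., AMS, 2000.
\bibitem{Che} G. Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, LMS Lecture Notes 414 (2014).
\bibitem{D1} P. Daniels, P. van Hoften, D. Kim, M. Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties}, arXiv:2408.01348.
\bibitem{D2} P. Daniels, P. van Hoften, D. Kim, M. Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties II}, arXiv:2603.24921.
\bibitem{EP} M. Emerton, V. Pa\v sk\=unas, \emph{On the density of supercuspidal points of fixed regular weight in local deformation rings and global Hecke algebras}, arXiv:1809.06598.
\bibitem{FS} L. Fargues, P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
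\bibitem{FiS} J. Fintzen, S. W. Shin, \emph{Congruences of algebraic automorphic forms and supercuspidal representations}, arXiv:2009.08476.
\bibitem{HT} M. Harris, R. Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Studies 151, 2001.
\bibitem{Howe} S. Howe, \emph{The spectral $p$-adic Jacquet-Langlands correspondence and a question of Serre}, Compos. Math. 158 (2022).
\bibitem{KMS} M. Kisin, K. Madapusi Pera, S. W. Shin, \emph{Honda-Tate theory for Shimura varieties}, Duke Math. J. 171 (2022).
\bibitem{KSZ} M. Kisin, S. W. Shin, Y. Zhu, \emph{The stable trace formula for Shimura varieties of abelian type}, arXiv:2110.05381, version of November 2026.
\bibitem{K86} R. Kottwitz, \emph{Stable trace formula: elliptic singular terms}, Math. Ann. 275 (1986).
\bibitem{K88} R. Kottwitz, \emph{Tamagawa numbers}, Ann. of Math. 127 (1988).
\bibitem{K90} R. Kottwitz, \emph{Shimura varieties and $\lambda$-adic representations}, in Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.
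\bibitem{KS1} A. Kret, S. W. Shin, \emph{Galois representations for general symplectic groups}, arXiv:1609.04223.
\bibitem{KS2} A. Kret, S. W. Shin, \emph{Galois representations for even general special orthogonal groups}, arXiv:2010.08408.
\bibitem{Lab} J.-P. Labesse, \emph{Stable twisted trace formula: elliptic terms}, J. Inst. Math. Jussieu 3 (2004).
\bibitem{LS} K.-W. Lan, B. Stroh, \emph{Nearby cycles of automorphic \'etale sheaves, II}, in Cohomology of arithmetic groups, Springer, 2018.
\bibitem{Loo} E. Looijenga, \emph{$L^2$-cohomology of locally symmetric varieties}, Compos. Math. 67 (1988).
\bibitem{Mac} I. G. Macdonald, \emph{Spherical functions on a group of $p$-adic type}, Ramanujan Institute, 1971.
\bibitem{Pau} A. Paulin, \emph{Local to global compatibility on the eigencurve $(l\neq p)$}, arXiv preprint, 2007.
\bibitem{Pink} R. Pink, \emph{On $\ell$-adic sheaves on Shimura varieties and their higher direct images in the Baily-Borel compactification}, Math. Ann. 292 (1992).
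\bibitem{PR} V. Platonov, A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.
\bibitem{RZ} M. Rapoport, T. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Studies 141, 1996.
\bibitem{SS} L. Saper, M. Stern, \emph{$L_2$-cohomology of arithmetic varieties}, Ann. of Math. 132 (1990).
\bibitem{Sch} P. Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).
\bibitem{SW} P. Scholze, J. Weinstein, \emph{Moduli of $p$-divisible groups}, Camb. J. Math. 1 (2013).
\bibitem{Ser} J.-P. Serre, \emph{Two letters on quaternions and modular forms (mod $p$)}, Israel J. Math. 95 (1996).
\bibitem{Shin} S. W. Shin, \emph{Weak transfer from classical groups to general linear groups}, Essential Number Theory 3 (2024).
\bibitem{VZ} D. Vogan, G. Zuckerman, \emph{Unitary representations with non-zero cohomology}, Compos. Math. 53 (1984).
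\end{thebibliography}
\end{document}
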